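# A short proof of the $C^{1,1}$ regularity of envelopes with prescribed singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of McCleerey's theorem that quasi-plurisubharmonic envelopes with prescribed analytic singularities are locally $C^{1,1}$ on a Zariski open set. No Monge–Ampère equation is used. We bound the second differences of the envelope directly, by applying Kiselman's minimum principle to small holomorphic discs. The same proof gives $C^{1,1}$ regularity of envelopes on the ample locus of every big class, nef or not.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n$ with a Hermitian form $\omega$. Let $\theta$ be a smooth closed real $(1,1)$-form, and write $dd^c=i\partial\bar\partial$. Given a continuous function $u$ and a quasi-plurisubharmonic (quasi-psh) function $\psi$, put

$$\mathcal F=\{v\in \mathrm{PSH}(X,\theta):\ v\le u,\ \ v\le\psi+O(1)\},\qquad P=\sup_{v\in\mathcal F}v .$$

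The constant in $O(1)$ may depend on $v$. The envelope with singularities prescribed by $\psi$ is the upper semicontinuous regularization $P_{[\psi]}(u)=P^*$.

**Theorem A** (McCleerey [Mc, Theorem 1.1]). *Let $X$ be Kähler and $u\in C^\infty(X)$. Let $\gamma$ be a smooth closed real $(1,1)$-form, and let $\psi\in\mathrm{PSH}(X,\gamma)$ have analytic singularities. Assume that $[\theta]$ is big, that $[\theta-\gamma]$ is nef, and that either*

1. *$[\theta-\gamma]$ is big, or*
2. *$\int_X\langle(\gamma+dd^c\psi)^n\rangle>0$.*

*Then $P_{[\psi]}(u)\in C^{1,1}_{\rm loc}(X\setminus Y)$, where $Y$ is the proper analytic set $E_{nK}(\theta-\gamma)\cup\mathrm{Sing}(\psi)$ in case (1), and $\mu(E_{nK}(\tilde\gamma))\cup\mathrm{Sing}(\psi)$ in case (2).*

Here $E_{nK}$ is the non-Kähler locus and $\mu:\tilde X\to X$ resolves the singularities of $\psi$. Thus $\tilde X$ is compact Kähler and

$$\mu^*(\gamma+dd^c\psi)=\tilde\gamma+[D],$$

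where $D$ is an effective $\mathbb R$-divisor and $\tilde\gamma$ is a smooth closed semipositive form. The non-pluripolar mass in (2) equals $\int_{\tilde X}\tilde\gamma^n$.

### Previous results

For bounded $\psi$, the $C^{1,1}$ regularity of the envelope on the ample locus is due to Berman [Be1] for big line bundles, to Tosatti [To] and Chu–Zhou [CZ] for Kähler classes, and to Chu–Tosatti–Weinkove [CTW] for nef and big classes. For general big classes, Di Nezza–Trapani [DT] proved that the Laplacian is locally bounded there, repairing an argument of Berman–Demailly [BD]. This weaker bound is the best result I know of in that generality; see also the recent account in [DR]. Ross–Witt Nyström [RWN] proved $C^{1,1}$ regularity for line bundles when $e^\psi$ is Hölder continuous.

The only proof of Theorem A that I know of is McCleerey's, which reduces it to [CTW, Theorem 1.3]. That theorem is proved by solving Berman's family of Monge–Ampère equations [Be2] with the Aubin–Yau theorem. It then needs uniform estimates for the solutions, their gradients, their Laplacians, and the largest eigenvalue of their real Hessians.

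### What is new

We replace this whole chain by a direct proof of the following statement.

**Theorem B.** *Let $u\in C^{1,1}(X)$, and let $\psi$ be quasi-psh with $e^\psi$ Hölder continuous. Suppose that there are a quasi-psh function $\rho$ and $\varepsilon>0$ such that*

$$\theta+dd^c\rho\ge\varepsilon\omega,\qquad \rho\le\psi+O(1).$$

*Then $P_{[\psi]}(u)$ is $C^{1,1}_{\rm loc}$ on the open set where $\rho$ is locally bounded.*

Theorem A follows in a few lines (Section 5), and nefness is not needed in case (1). Taking $\psi=0$ gives the following corollary, which to my knowledge is new for transcendental classes that are not nef.

**Corollary C.** *If $[\theta]$ is big and $u\in C^{1,1}(X)$, then $\sup\{v\in\mathrm{PSH}(X,\theta):v\le u\}$ is $C^{1,1}_{\rm loc}$ on $X\setminus E_{nK}(\theta)$.*

Several ideas are borrowed. Building a competitor from a symmetric second difference goes back to Bedford–Taylor [BT]. Taking a Kiselman–Legendre transform, mixing it with a Kähler current, and bounding the minimizing radius from below is the scheme of [BD], which builds on [D1]. Envelopes over holomorphic discs go back to Poletsky [Po], and the hypothesis on $e^\psi$ comes from [RWN].

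The new step is to replace Demailly's regularization in [BD] by a supremum over all small holomorphic discs, penalized by an energy. This family of discs does not depend on coordinates, yet in any chart a disc can be moved holomorphically by translation. So no gluing and no Hessian estimate for a regularization are needed. A supremum also controls each real direction separately, whereas an average controls only the Laplacian.

### Tools

Besides elementary properties of psh functions, the proof of Theorem B uses three textbook facts.

* **Kiselman's minimum principle** ([Ki]; [D2, I.7]). Let $B\subset\mathbb C^n$ be a ball. If $F(z,w)$ is psh on $B\times\{0<|w|<\delta\}$ and depends only on $(z,|w|)$, then $\inf_wF(z,w)$ is psh on $B$ or identically $-\infty$.
* **Upper envelopes** ([D2, I.5]). If $S$ is the supremum of a family of psh functions that is locally uniformly bounded above, then $S^*$ is psh and $S^*=S$ almost everywhere.
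* **Morrey's inequality.** There is a universal $C_0$ such that $|h(w)-h(0)|\le C_0\|\nabla h\|_{L^4(\mathbb D)}$ for every Lipschitz function $h$ on the closed unit disc $\overline{\mathbb D}\subset\mathbb C$.

## 2. Small discs

Subtracting constants from $\psi$ and $\rho$ does not change $\mathcal F$. So we assume

$$\rho\le\psi\le-1,\qquad \rho\le u .$$

Then $\rho\in\mathcal F$ and $\rho\le P\le u$. Fix $N\ge1$ such that $e^\psi$ is Hölder continuous with exponent $1/N$.

Let $B_r\subset\mathbb C^n$ be the ball of radius $r$ about $0$. Fix finitely many charts with image $B_3$ whose balls $B_1$ cover $X$. In each chart write $\theta=dd^c\phi$ with $\phi$ smooth. We take the charts so small that

$$|\xi|^4_{\omega(p)}\le2\,|\xi|^4_{\omega(q)}\qquad(p,q\in B_2,\ \xi\in\mathbb C^n).\tag{1}$$

A *disc* is a map $f:\overline{\mathbb D}\to X$ that is holomorphic near $\overline{\mathbb D}$. Its *centre* is $f(0)$ and its *energy* is

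$$\mathcal E(f)=\int_{\mathbb D}|f'|_\omega^4\,dA .$$

We call $f$ *small* if $\mathcal E(f)<2$.

Let $\mathcal G$ be the set of discs $g:\overline{\mathbb D}\to B_1\subset\mathbb C^n$ with $g(0)=0$. These satisfy $|g(w)|\le|w|$. By Cauchy's estimates, their derivatives of any fixed order are uniformly bounded on $\{|w|\le1/2\}$.

Morrey's inequality, applied to $w\mapsto\mathrm{dist}(f(0),f(w))$, shows that a small disc stays within distance $2C_0$ of its centre. We now replace $\omega$ by a large multiple and decrease $\varepsilon$ accordingly. This preserves (1) and ensures that, in each chart,

$$\text{every small disc with centre } z\in B_1 \text{ has the form } z+g \text{ with } g\in\mathcal G.\tag{2}$$

From now on, the constants $C,K,A,a$ depend only on the data fixed so far. They never depend on the competitor $v$, the parameter $\delta$, the disc or the point.

For a function $h$ and a disc $f$, write

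$$h_f(w)=\tfrac12\big(h(f(w))+h(f(-w))\big).$$

**Lemma 1.** *There is $K>0$ such that, in each chart and for all $v\in\mathrm{PSH}(X,\theta)$, $g\in\mathcal G$ and $0<\delta\le1/2$, the function*

$$\phi(z)+K\delta^2|z|^2+v_{z+g}(w)+K|w|^2\tag{3}$$

*is psh on $B_1\times\{|w|<\delta\}$.*

*Proof.* Put $R(z,w)=\phi_{z+g}(w)-\phi(z)$. Its $C^4$ norm on $B_1\times\{|w|\le1/2\}$ is bounded independently of $g$. It is even in $w$ and vanishes on $\{w=0\}$. The same then holds for $R_{z_j\bar z_k}$, while $R_{z_j\bar w}$ is odd in $w$. Hence

$$R_{z_j\bar z_k}=O(|w|^2),\qquad R_{z_j\bar w}=O(|w|),\qquad R_{w\bar w}=O(1),$$

uniformly in $g$. For $|w|<\delta$, the Levi form of $R$ on a vector $(\xi,\eta)$ is therefore at most

$$C\big(\delta^2|\xi|^2+\delta|\xi||\eta|+|\eta|^2\big)\le K\big(\delta^2|\xi|^2+|\eta|^2\big).$$

So $K\delta^2|z|^2+K|w|^2-R$ is psh. The function $(\phi+v)_{z+g}(w)$ is also psh, because the maps $(z,w)\mapsto z+g(\pm w)$ are holomorphic. The sum of these two functions is (3). $\square$

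## 3. A competitor built from discs

Fix $v\in\mathcal F$ and $0<\delta\le1/2$. For a small disc $f$, define

$$M_f(t)=\max_{|w|=t}v_f(w)+Kt^2,\qquad L(f)=\inf_{0<t<\delta}\Big\{M_f(t)+\delta^2\log\frac\delta t\Big\}.$$

By (2) and Lemma 1, $v_f(w)+K|w|^2$ is subharmonic, or identically $-\infty$, on $\{|w|<\delta\}$. The maximum principle shows that

$$M_f\text{ is nondecreasing on }[0,\delta),\qquad M_f(0)=v(f(0)).\tag{4}$$

**Proposition 2.** *There is $A>0$ such that every small disc $f$ whose centre $x$ satisfies $\rho(x)>-\infty$ obeys*

$$L(f)<P(x)+A\,|\rho(x)|\,\delta^2 .$$

*Proof.* Define a function on $X$ by

$$U(x)=\sup\big\{L(f)-\delta^2\mathcal E(f):\ f\text{ is a small disc with centre }x\big\}.$$

Constant discs show that $U\ge v$. We will show that $U^*$ lies in $\mathcal F$ after a correction of order $\delta^2$.

**Step 1: upper bounds.** Let $f$ be a small disc with centre $x$. By (2), the $C^{1,1}$ norm of $u\circ f$ on $\{|w|\le1/2\}$ is uniformly bounded. So $v_f(w)\le u_f(w)\le u(x)+C|w|^2$ there. Letting $t\to\delta$ in the definition of $L(f)$ gives

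$$U^*\le u+C\delta^2.\tag{5}$$

If $\psi(x)>-\infty$, we may instead take $t=\delta e^{N\psi(x)}<\delta$. For $|w|=t$ we have $\mathrm{dist}(x,f(w))\le Ct$, and so

$$e^{\psi(f(w))}\le e^{\psi(x)}+Ct^{1/N}\le Ce^{\psi(x)} .$$

Since $v\le\psi+O(1)$, it follows that $L(f)\le\psi(x)-N\delta^2\psi(x)+C_v$, where $C_v$ is independent of $f$ and $x$. The function $\psi$ is continuous on the open set $\{\psi>-\infty\}$, so this bound passes to $U^*$ there. Hence

$$U^*+N\delta^2\psi\le\psi+C_v\quad\text{on }X,\tag{6}$$

the inequality being trivial where $\psi=-\infty$.

**Step 2: discs of energy less than $1$ suffice.** For a small disc $f$, put $\hat f(w)=f(w/2)$. Then $\mathcal E(\hat f)\le\frac14\mathcal E(f)$. Also $M_{\hat f}(t)\ge M_f(t/2)$, which gives

$$L(\hat f)\ge L(f)-\delta^2\log2 .$$

If $1\le\mathcal E(f)<2$, then $\mathcal E(\hat f)<1$ and $\mathcal E(f)-\mathcal E(\hat f)\ge\frac34>\log2$. Therefore

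$$L(\hat f)-\delta^2\mathcal E(\hat f)\ge L(f)-\delta^2\mathcal E(f).$$

So $U$ is unchanged if the supremum is restricted to discs with $\mathcal E(f)<1$.

**Step 3: positivity.** Work in one chart. Let $\mathcal G'$ be the set of $g\in\mathcal G$ such that $z+g$ is small for *every* $z\in B_1$. By (1) and (2), any disc with centre $z\in B_1$ and energy less than $1$ equals $z+g$ for some $g\in\mathcal G'$. By Step 2,

$$U(z)=\sup_{g\in\mathcal G'}\big\{L(z+g)-\delta^2\mathcal E(z+g)\big\}\qquad(z\in B_1).\tag{7}$$

The index set now does not depend on $z$.

Fix $g\in\mathcal G'$. The maximum of (3) over all rotations of $w$ is upper semicontinuous, because the circle is compact, and is therefore psh. Add the function $\delta^2\log(\delta/|w|)$, which is pluriharmonic for $w\ne0$, and apply Kiselman's minimum principle. This shows that

$$\phi(z)+K\delta^2|z|^2+L(z+g)\quad\text{is psh on }B_1 .$$

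It is not identically $-\infty$, since $L(z+g)\ge v(z)$ by (4).

In the energy

$$\mathcal E(z+g)=\int_{\mathbb D}|g'(w)|^4_{\omega(z+g(w))}\,dA(w),$$

the variable $z$ enters only through the smooth coefficients of $\omega$. Its second derivatives in $z$ are thus bounded by a constant times $\int_{\mathbb D}|g'|^4\,dA$. This integral is comparable to $\mathcal E(z+g)<2$. Hence $C|z|^2-\mathcal E(z+g)$ is psh.

By (7), $\phi+(K+C)\delta^2|z|^2+U$ is a supremum of psh functions on $B_1$, and it is bounded above by (5). Since this holds in every chart, $U^*$ is quasi-psh on $X$ and

$$\theta+dd^cU^*\ge-C\delta^2\omega.\tag{8}$$

**Step 4: comparison with $P$.** Put $W=U^*+N\delta^2\psi-C\delta^2$, with $C$ as in (5). Recall that $\psi$ is negative and quasi-psh. By (5), (6) and (8), there is a constant $a>0$ such that

$$W\le u,\qquad W\le\psi+O(1),\qquad \theta+dd^cW\ge-a\delta^2\varepsilon\omega .$$

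Consequently

$$\frac{W+a\delta^2\rho}{1+a\delta^2}\in\mathcal F .$$

This function is therefore at most $P$. Where $\rho>-\infty$, we get

$$W\le P+a\delta^2(P-\rho)\le P+a\delta^2(u-\rho).$$

For $f$ and $x$ as in the statement, we conclude that

$$L(f)\le U(x)+2\delta^2\le P(x)+\delta^2\Big(2+C+N|\psi(x)|+a\big(u(x)-\rho(x)\big)\Big).$$

Since $1\le|\psi|\le|\rho|$ and $u$ is bounded, the proposition follows. $\square$

The constant $C_v$ was used only to check membership in $\mathcal F$. So $A$ does not depend on $v$.

## 4. Proof of Theorem B

Fix $x$ with $\rho(x)>-\infty$ and a small disc $f$ with centre $x$. Put $b=A|\rho(x)|$. Given $0<r\le\frac12e^{-b-1}$, set $\delta=re^{b+1}$. Let $v\in\mathcal F$ satisfy $v(x)\ge P(x)-\delta^2$.

By Proposition 2, there is $t\in(0,\delta)$ with

$$M_f(t)+\delta^2\log\frac\delta t<P(x)+b\delta^2 .$$

By (4), $M_f(t)\ge v(x)\ge P(x)-\delta^2$. Hence $\log(\delta/t)<b+1$, that is, $t>r$. Using (4) again,

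$$v_f(r)\le M_f(r)\le M_f(t)\le P(x)+be^{2b+2}r^2 .$$

The family $\mathcal F$ is closed under finite maxima, so $v$ can be chosen to approximate $P$ simultaneously at $x$, $f(r)$ and $f(-r)$. Thus

$$P_f(r)\le P(x)+be^{2b+2}r^2.\tag{9}$$

Fix $\sigma\in(0,1)$ such that, in each chart, the discs $f(w)=x+\sigma w\xi$ with $x\in B_1$ and $|\xi|=1$ are small. Let $\Omega\subset B_1$ be an open set on which $\rho$ is bounded. Applying (9) to these discs gives constants $\Lambda,s_0>0$ such that

$$P(x+s\xi)+P(x-s\xi)-2P(x)\le\Lambda s^2\qquad(x\in\Omega,\ |\xi|=1,\ 0<s<s_0).\tag{10}$$

The function $P^*$ is $\theta$-psh and equals $P$ almost everywhere. Integrate (10) against a nonnegative test function, divide by $s^2$, and let $s\to0$. This gives $\partial_\xi^2P^*\le\Lambda$ on $\Omega$ in the sense of distributions, where $\partial_\xi$ is the real directional derivative. On the other hand, $\theta$-plurisubharmonicity gives $\partial_\xi^2P^*+\partial_{i\xi}^2P^*\ge-C$. Therefore

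$$-C-\Lambda\le\partial_\xi^2P^*\le\Lambda\quad\text{on }\Omega,\ \text{for every unit vector }\xi .$$

By polarization, all second derivatives of $P^*$ lie in $L^\infty(\Omega)$. So $P^*$ agrees almost everywhere on $\Omega$ with a $C^{1,1}_{\rm loc}$ function. The two agree everywhere, because a quasi-psh function is at each point the limit of its averages over small balls. This proves Theorem B. $\square$

## 5. Proof of Theorem A and Corollary C

It remains to exhibit $\rho$. We use the two standard facts which already underlie the assertion that $Y$ is a proper analytic set.

* If $[\alpha]$ is big, then $E_{nK}(\alpha)$ is a proper analytic set. Moreover there is a quasi-psh function $\chi$, locally bounded off $E_{nK}(\alpha)$, such that $\alpha+dd^c\chi$ dominates a Hermitian form [Bo, Theorem 3.17].
* On a compact Kähler manifold, a nef class with positive top self-intersection is big [DP, Theorem 2.12].

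Corollary C follows from Theorem B by taking $\psi=0$ and $\rho=\chi$, with $\alpha=\theta$.

For Theorem A, take $\omega$ to be Kähler. Locally $e^\psi=(\sum_j|f_j|^2)^ce^h$, with $f_j$ holomorphic, $c>0$ and $h$ smooth. So $e^\psi$ is Hölder continuous.

**Case (1).** Choose $\chi$ as above for $\alpha=\theta-\gamma$, and put $\rho=\psi+\chi$. Then

$$\theta+dd^c\rho\ge\theta-\gamma+dd^c\chi\ge\varepsilon\omega$$

for some $\varepsilon>0$. Also $\rho\le\psi+O(1)$, and $\rho$ is locally bounded off $Y$.

**Case (2).** The form $\tilde\gamma$ is semipositive and $\int_{\tilde X}\tilde\gamma^n>0$, so $[\tilde\gamma]$ is big. Choose $\chi$ on $\tilde X$ as above for $\alpha=\tilde\gamma$. Then $\tilde\gamma+dd^c\chi\ge2\varepsilon\mu^*\omega$ for some $\varepsilon>0$, so $\mu^*\psi+\chi$ is $\mu^*(\gamma-2\varepsilon\omega)$-psh. Since $\mu$ is a modification,

$$\mu^*\psi+\chi=\mu^*\rho_0\quad\text{for some }\rho_0\in\mathrm{PSH}(X,\gamma-2\varepsilon\omega).$$

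This identity shows that $\rho_0\le\psi+O(1)$ and that $\rho_0$ is locally bounded off $Y$. As $[\theta-\gamma]$ is nef, there is a smooth function $\tau$ with $\theta-\gamma+dd^c\tau\ge-\varepsilon\omega$. Then $\rho=\rho_0+\tau$ satisfies $\theta+dd^c\rho\ge\varepsilon\omega$.

In both cases, Theorem B gives $P_{[\psi]}(u)\in C^{1,1}_{\rm loc}(X\setminus Y)$. $\square$

The separate results of [Mc] on manifolds with boundary are not considered here.
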